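\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\fm{\mathfrak{m}}
\def\tr{\operatorname{tr}}
\def\Hom{\operatorname{Hom}}

\begin{document}

\title{Knots are determined by link concordance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a knot is determined up to isotopy by the set of topological
concordance classes of links that have it as first component. The reason is
that every knot is a component of a link with the following property: any
concordance of the link restricts, on that component, to a concordance whose
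group has a quotient resembling the group of a ribbon concordance. In
particular every nontrivial knot, even one with Alexander polynomial one, lies
in a link in which no locally flat concordance can unknot it. The proof uses a
parity count of unitary representations, holonomy perturbations, and
equivariant linking numbers.
\end{abstract}

\maketitle

\section{Introduction}

How much of the knot type of a component survives when a link is changed by a
concordance? If $L$ has first component $K$, then the first component $K'$ of
any link concordant to $L$ is concordant to $K$. Cha and Ruberman \cite{CR}
asked which knots $K'$ actually occur.

Not all of them do. Cochran \cite{Co} and Cochran--Orr \cite{CO} found links
with slice components that cannot all be unknotted by a concordance. Cha and
Ruberman gave topologically slice examples in the smooth category, and in the
topological category they excluded any given finite list of Alexander
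polynomials for~$K'$. Davis and Park \cite{DP} found links with slice
components in which no single component can be unknotted. These results concern
specially constructed knots, and the topological obstructions need the
component to have a nontrivial Alexander module. This limitation looks natural
in view of Freedman's theorem that a knot with Alexander polynomial one has a
slice disk with group $\Z$ \cite{FQ}.

We treat all knots at once. Write $K\preceq K'$ if $K$ can always be replaced
by $K'$, that is, if every link with first component $K$ is topologically
concordant to a link with first component~$K'$. This relation is reflexive and
transitive. Our main result is that it is a partial order.

\begin{theorem}\label{thm:main}
If $K\preceq K'$ and $K'\preceq K$, then the oriented knots $K$ and $K'$ are
isotopic.
\end{theorem}

Thus, given any two distinct knots, one of them is the first component of a
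link which is not topologically concordant to any link having the other as
first component. The same then holds for smooth concordance.

Write $\pi_K$ for the group of $K$. If $W$ is the exterior of a ribbon
concordance from $K$ up to $K'$, then $\pi_K\to\pi_1W$ is injective and
$\pi_{K'}\to\pi_1W$ is surjective \cite{Gor}. A locally flat concordance with
these two properties is called \emph{homotopy ribbon} \cite{FKLNP}.
Theorem~\ref{thm:main} rests on the fact that additional components can force
an arbitrary concordance to behave in a similar way.

\begin{theorem}\label{thm:ribbon}
For every knot $K$ and every integer $N$ there is a link $L$ with first
component $K$ which has the following property. Suppose $L$ is topologically
concordant to a link with first component $K'$, and let $W$ be the exterior of
the annulus joining $K$ to~$K'$. Then $\pi_1W$ has a quotient $Q$ such that:
\begin{enumerate}
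\item the homomorphism $\pi_K\to Q$ is injective;
\item its image is conjugate to a subgroup of the image of $\pi_{K'}$;
\item every unitary representation of $\pi_K$ of dimension at most $N$ extends
to~$Q$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:unknot}
Every nontrivial knot is the first component of a link which is not
topologically concordant to any link with unknotted first component.
\end{corollary}

Indeed, if $K'$ is trivial then (1) and (2) make $\pi_K$ cyclic.
Corollary~\ref{cor:unknot} applies, for instance, to ribbon knots with
Alexander polynomial one.

\begin{corollary}\label{cor:order}
Suppose distinct knots $K$ and $K'$ are joined by a topological concordance
whose exterior $W$ has $\pi_{K'}\to\pi_1W$ surjective. Then $K\preceq K'$ and
$K'\not\preceq K$. In particular, topological homotopy ribbon concordance is a
partial order.
\end{corollary}

This contains Agol's theorem \cite{Ag} that ribbon concordance is a partial
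order. His argument applies when $W$ is built from $1$- and $2$-handles (see
also \cite{AR}); no handle decomposition is assumed here.

The proofs have four ingredients. First, a unitary representation of a link
group extends over every concordance, provided that it lies in a real analytic
family which approaches the trivial representation. The model for this is the
theorem of Gerstenhaber and Rothaus \cite{GR}, applied to ribbon concordances
by Gordon \cite{Gor}, and the equations we solve are those of Levine's
algebraic closure \cite{Le}. Second, after adding components we can place all
irreducible representations of a given dimension in one such family. Here we
use holonomy perturbations, as studied by Goldman \cite{Gol} and Herald
\cite{He}; the idea of stacking many of them appears in Zentner's work
\cite{Ze}. Third, one more component forces the containment in
Theorem~\ref{thm:ribbon}(2), through an equivariant self-linking number of the
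kind considered by Schneiderman \cite{Sc}. Finally, we adapt Agol's argument
with real representation varieties \cite{Ag}.

Section~\ref{sec:obstructions} contains the two general restrictions on
concordances, Theorems~\ref{thm:extension} and~\ref{thm:containment}. In
Section~\ref{sec:examples} we construct the links of Theorem~\ref{thm:ribbon}.
Theorem~\ref{thm:main} and Corollary~\ref{cor:order} are proved in
Section~\ref{sec:order}.

\section{Fundamental groups of link concordances}\label{sec:obstructions}

Links are ordered and oriented and lie in $S^3$. A concordance is a union of
disjoint locally flat annuli in $S^3\times[0,1]$; these have normal bundles
\cite{FQ}. We write $E_L$ for the exterior of a link $L$ and $\pi_L$ for its
fundamental group.

In this section $V$ is the exterior of a concordance from $L$ to~$L'$. By
Alexander duality $H_*(V,E_L)=0=H_*(V,E_{L'})$, and $\pi_1V$ is normally
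generated by the meridians of~$L$. Let $G=G(V)$ be the largest residually
torsion-free nilpotent quotient of~$\pi_1V$. By Stallings' theorem \cite{St},
$\pi_L\to\pi_1V$ induces isomorphisms on all lower central quotients. Hence
every homomorphism from $\pi_L$ to a torsion-free nilpotent group
\emph{extends to $G$}, meaning that it factors through $\pi_L\to G$.

\subsection*{Obstructions from unitary representations}

For a finitely generated group $\Pi$, let $R_N(\Pi)=\Hom(\Pi,U(N))$. This is a
compact real algebraic set. An \emph{analytic family} of representations is a
map $z\mapsto\rho_z$ from a connected real analytic manifold $Z$ to
$R_N(\Pi)$ whose matrix entries are real analytic.

\begin{theorem}\label{thm:extension}
Let $\{\rho_z\}_{z\in Z}$ be an analytic family in $R_N(\pi_L)$ whose closure
contains the trivial representation. Then every $\rho_z$ extends to a
representation $G\to U(N)$.
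\end{theorem}

Choose generators $x=(x_1,\dots,x_n)$ of $\pi_L$ and $y=(y_1,\dots,y_m)$
of~$\pi_1V$. By normal generation there are relations
\begin{equation}\label{eq:system}
y_i=w_i(x,y),\qquad i=1,\dots,m,
\end{equation}
in $\pi_1V$, where each word $w_i$ is a product of conjugates of the
$x_j^{\pm1}$. We regard \eqref{eq:system} as a system of equations for
$y\in U(N)^m$ with parameter $x\in U(N)^n$. A solution is
\emph{nondegenerate} if the derivative of $y\mapsto(y_iw_i(x,y)^{-1})_i$ is
invertible there.

\begin{lemma}\label{lem:local}
Every $\rho\in R_N(\pi_L)$ sufficiently close to the trivial representation has
exactly one extension to $G$, and this extension is a nondegenerate solution
of~\eqref{eq:system}.
\end{lemma}

\begin{proof}
For $x=1$ the system reads $y=1$. By the implicit function theorem and the
compactness of $U(N)^m$, for $x$ near $1$ it has exactly one solution $y(x)$.
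This solution is nondegenerate and analytic in~$x$. We must show that
$(x,y(x))$ satisfies the relations of $G$ whenever $x$ satisfies those
of~$\pi_L$.

Let $\cO$ be the ring of germs at $1$ of real analytic functions on $U(N)^n$,
modulo the ideal generated by the equations defining $R_N(\pi_L)$. Let $\fm$ be
its maximal ideal. The tautological representation of $\pi_L$ over
$(\cO/\fm^k)\otimes\C$ takes values in the group of matrices congruent to $1$
modulo~$\fm$. That group is torsion-free nilpotent, so the representation
extends to $G$, and the images of the $y_i$ solve~\eqref{eq:system}.

The system has only one solution in that group. Indeed $x\equiv1$ modulo $\fm$,
so $y\equiv y'$ modulo $\fm^j$ implies $w_i(x,y)\equiv w_i(x,y')$
modulo~$\fm^{j+1}$. Thus the extension is given by $y(x)$, and every relation
of $G$ holds for $(x,y(x))$ modulo $\fm^k$ for all~$k$. By Krull's intersection
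theorem it holds over $\cO$, and so on a neighborhood of the trivial
representation in $R_N(\pi_L)$. Finitely many relations suffice to define the
algebraic set $R_N(G)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
The analytic functions on $Z$ form an integral domain. Hence the real
polynomials vanishing on all the $\rho_z$ form a prime ideal, which defines an
integral affine $\R$-scheme~$Y$.

Let $S\to Y$ be the scheme of pairs $(x,y)$ such that $x\in Y$, the Jacobian
determinant of \eqref{eq:system} is nonzero, and $(x,y)$ satisfies all
relations of~$G$. Here $U(N)$ is regarded as a real algebraic group. The scheme
of nondegenerate solutions of \eqref{eq:system} is \'etale and of finite type
over $Y$, and $S$ is closed in it. So the generic fiber of $S\to Y$ is finite
\'etale, of some degree $d\ge0$. Therefore $S\to Y$ is finite \'etale of degree
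$d$ over a nonempty Zariski open set $Y_0\subset Y$. Nonreal points of a fiber
come in conjugate pairs, so each real point of $Y_0$ has a number of real
preimages congruent to $d$ modulo~$2$.

The set $Z_0=\{z\mid\rho_z\in Y_0\}$ is dense in $Z$, since its complement lies
in the zero set of a nonzero analytic function. Hence some $\rho_z$ with
$z\in Z_0$ is close enough to the trivial representation for
Lemma~\ref{lem:local} to apply. It has exactly one real preimage, so $d$ is
odd. It follows that $\rho_z$ extends to $G$ for every $z\in Z_0$. Finally, the
image of the compact set $R_N(G)$ in $R_N(\pi_L)$ is closed, so it contains
every~$\rho_z$.
\end{proof}

\subsection*{Obstructions from equivariant linking numbers}

\begin{theorem}\label{thm:containment}
For every link $L$ there is a knot $\alpha\subset E_L$ with the following
property. Suppose $L\cup\alpha$ is concordant to $L'\cup\alpha'$, and let $V$
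be the exterior of the annuli joining $L$ to~$L'$. Then the image of $\pi_L$ in
$G(V)$ is conjugate to a subgroup of the image of~$\pi_{L'}$.
\end{theorem}

We use the following coefficients. The group $G$ is bi-orderable. Fix a
bi-invariant order, and let $\cD=\Q((G))$ be the Malcev--Neumann division ring
of formal series with well-ordered support. For a subgroup $H\le G$, the series
supported in $H$ form a division subring~$\cD_H$.

By a theorem of Jaikin-Zapirain \cite{JZ}, for a residually torsion-free
nilpotent group the division subring of $\cD$ generated by $\Q G$, which is
Hughes-free, is the universal division ring of fractions of~$\Q G$. In
particular, the rank over $\cD$ of a matrix over $\Q G$ is at least the rank of
its augmentation. So a finite free $\Q G$-complex which is acyclic over $\Q$ is
acyclic over~$\cD$. The pairs $(V,E_L)$ and $(V,E_{L'})$ have the homotopy type
of finite CW pairs, and we conclude that
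\begin{equation}\label{eq:acyclic}
H_*(V,E_L;\cD)=0=H_*(V,E_{L'};\cD).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:containment}]
Let $a_1,\dots,a_r$ generate~$\pi_L$. Start with a small unknot in~$E_L$. For
each $i$, push a finger of it around a loop representing $a_i$, and clasp it
with the original unknot by a positive crossing change. Call the
result~$\alpha$. It bounds an immersed disk in $E_L\times(-1,0]$ whose double
points are all positive and have group elements $a_1,\dots,a_r$.

Given the concordance, attach the collar $E_L\times[-1,0]$ to~$V$. Let
$C_\alpha\subset V$ be the annulus from $\alpha$ to $\alpha'$, and let
$C_\beta$ be a disjoint parallel copy, with ends $\beta$ and~$\beta'$. Cap off
$\alpha$ and $\beta$ by the immersed disk and a nearby copy of it. This gives
immersed disks $D_\alpha$ and $D_\beta$ with boundaries $\alpha'$ and $\beta'$,
which meet only in the collar.

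Let $H\le G$ be the image of $\pi_{L'}$. In the $G$-cover of $V$, let
$\widetilde E$ be the component of the preimage of $E_{L'}$ with
stabilizer~$H$. Lift $D_\alpha$ and $D_\beta$ side by side so that their
boundaries lie in $\widetilde E$, and use the same letters for the lifts. For
transverse chains in the cover put $u\cdot v=\sum_{h\in G}(u,hv)\,h$, where
$(\ ,\ )$ is the integer intersection number. Then
\[
D_\alpha\cdot D_\beta=g\Big(c+\sum_{i=1}^r(a_i+a_i^{-1})\Big)g^{-1}\in\Z G
\]
for some $c\in\Z$ and some $g\in G$ determined by the choice of lifts.

The cycle $\alpha'$ is zero in $H_1(V;\cD)$. By \eqref{eq:acyclic} it is zero
in
\[
H_1(E_{L'};\cD)=\cD\otimes_{\cD_H}H_1(E_{L'};\cD_H).
\]
So $\alpha'=\partial b$ for a $2$-chain $b$ in $E_{L'}$ with coefficients
in~$\cD_H$. Consider the intersection pairing
$H_2(V;\cD)\times H_2(V,\partial V;\Z G)\to\cD$. By \eqref{eq:acyclic}, the
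cycle $D_\alpha-b$ is homologous to a cycle in $E_L\times\{-1\}$, and $D_\beta$
misses this set. So $D_\alpha-b$ pairs to zero with~$D_\beta$. Computing the
same pairing directly gives
\[
D_\alpha\cdot D_\beta=\pm\, b\cdot\beta'.
\]
The right side is an intersection number in $\widetilde E$, and so lies
in~$\cD_H$. Thus the support of $D_\alpha\cdot D_\beta$ is contained in~$H$.
All coefficients in the sum $\sum(a_i+a_i^{-1})$ are positive, so each
$ga_ig^{-1}$ is either trivial in $G$ or lies in this support. Hence
$ga_ig^{-1}\in H$ for all~$i$.
\end{proof}

\section{Examples}\label{sec:examples}

To apply Theorem~\ref{thm:extension} we need large analytic families. If
$L_0\subset L$ is a sublink, we regard representations of $\pi_{L_0}$ as
representations of $\pi_L$ which kill the meridians of the other components.

\subsection{Links with large analytic families}

\begin{theorem}\label{thm:family}
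For every link $L_0$ and every $N\ge2$ there are a link $L\supset L_0$ and an
analytic family in $R_N(\pi_L)$ which contains every irreducible
representation $\pi_{L_0}\to SU(N)$.
\end{theorem}

The new components will lie in a neighborhood of a Heegaard surface. Let
$\Sigma$ be a closed oriented surface of genus at least three. Let
$\widetilde X$ be the space of irreducible representations
$\pi_1\Sigma\to SU(N)$, and let $X$ be its quotient by conjugation. Both are
real analytic manifolds, the map $x\mapsto[x]$ is a principal $PU(N)$-bundle,
and $T_{[x]}X=H^1(\Sigma;\mathfrak{su}(N)_x)$. By the Narasimhan--Seshadri
theorem, $X$ is the moduli space of stable bundles of rank $N$ with trivial
determinant. This space is connected and simply connected \cite{DU}.

\begin{lemma}\label{lem:block}
There are a link $J\subset\Sigma\times(0,1)$, a conjugation invariant open
neighborhood $\Omega$ of $\widetilde X\times\{0\}$ in
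$\widetilde X\times\C^m$, and representations
$\rho_{x,\tau}\colon\pi_1(\Sigma\times[0,1]-J)\to SU(N)$, depending
analytically and equivariantly on $(x,\tau)\in\Omega$, such that:
\begin{enumerate}
\item $\rho_{x,\tau}$ restricts to $x$ on $\Sigma\times0$, and to an
irreducible representation $\Phi_\tau(x)$ on $\Sigma\times1$;
\item $\rho_{x,0}$ kills the meridians of $J$, so that $\Phi_0(x)=x$;
\item for each $x$, the map $\tau\mapsto[\Phi_\tau(x)]\in X$ is a submersion.
\end{enumerate}
\end{lemma}

\begin{proof}
Base points are joined by a vertical arc which misses~$J$. For $\tau\in\C$ and
$g\in SU(N)$, let $F_\tau(g)\in\mathfrak{su}(N)$ be the traceless part of
$\tau g-\bar\tau g^{-1}$. It commutes with~$g$.

First consider a single knot $\gamma\subset\Sigma\times(0,1)$, with meridian
$\mu$ and a longitude~$\lambda$. Collapse its exterior, starting from
$\Sigma\times1$, to a $2$-complex containing $\Sigma\times0$ and the boundary
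torus. Up to homotopy the torus has a single $2$-cell, attached
along~$[\mu,\lambda]$. Let $P$ be obtained by removing this cell and attaching
a disk along~$\mu$. The complex $P$ also results from gluing back the solid
torus and collapsing its $3$-cell. So $\Sigma\times0\to P$ is a homotopy
equivalence. We may assume that all vertices of $P$ lie in $\Sigma\times 0$.
Then, for every $x$, the coboundary map
\[
C^1(P,\Sigma\times0;\mathfrak{su}(N)_x)\longrightarrow
C^2(P,\Sigma\times0;\mathfrak{su}(N)_x)
\]
is an isomorphism.

Fix $x$ on $\Sigma\times 0$, and assign unknown elements of $SU(N)$ to the
remaining edges. Impose the relations given by the remaining $2$-cells of $P$,
except that $\mu=1$ is replaced by
\[
\mu=\exp F_\tau(\lambda).
\]
For $\tau=0$ there is a unique solution, and the linearization there is the
coboundary map above. The implicit function theorem gives a unique nearby
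solution for small $\tau$, analytic and equivariant in~$(x,\tau)$. In it $\mu$
commutes with $\lambda$, so it is a representation of the exterior of~$\gamma$.

The derivative of this solution at $0$ in the direction $\tau$ is a
$1$-cochain on $\Sigma\times[0,1]$ which vanishes on $\Sigma\times0$. Its
coboundary is Poincar\'e dual, up to sign, to the twisted cycle
$\gamma\otimes F_\tau(x(\gamma))$. Hence its restriction to $\Sigma\times1$ is,
up to sign, the Poincar\'e dual in $\Sigma$ of
\[
[\gamma\otimes F_\tau(x(\gamma))]\in H_1(\Sigma;\mathfrak{su}(N)_x).
\]
Under the trace form, this class pairs with a cocycle $u$ to give
$2\operatorname{Re}\big(\tau\tr(u(\gamma)x(\gamma))\big)$.

By \cite{Pr} there are $\gamma_1,\dots,\gamma_m\in\pi_1\Sigma$ such that the
trace of every element of $\pi_1\Sigma$ in an $N$-dimensional representation is
a polynomial in the traces of the~$\gamma_i$. We claim that for each
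$x\in\widetilde X$ the classes above, for $\gamma=\gamma_i$ and $\tau\in\C$,
span $H_1(\Sigma;\mathfrak{su}(N)_x)$. Suppose a cocycle $u$ annihilates them.
Then the linear map $\delta\colon\C[\pi_1\Sigma]\to M_N(\C)$ with
$\delta(\gamma)=u(\gamma)x(\gamma)$ has traceless values. It satisfies
$\delta(ab)=\delta(a)x(b)+x(a)\delta(b)$. If $x(a)=0$, it follows that
$\tr(\delta(a)x(b))=0$ for all $b$, and so $\delta(a)=0$ by irreducibility.
Thus $\delta$ descends to a derivation of $M_N(\C)$. This is inner, so $u$ is a
coboundary, which proves the claim.

Let $J$ consist of knots representing $\gamma_1,\dots,\gamma_m$ in consecutive
layers of $\Sigma\times[0,1]$, and apply the construction to each layer in
turn. The claim gives (3) at $\tau=0$. After shrinking $\Omega$, all three
properties hold.
\end{proof}

By (2) and (3), the map $([x],\tau)\mapsto([x],[\Phi_\tau(x)])$ is a submersion
to $X\times X$ which takes the zero section to the diagonal. Restrict it to the
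orthogonal complement of the kernel of its derivative along the zero section.
The restriction is a diffeomorphism near the zero section. Its inverse gives a
continuous function $\tau(p,q)$, defined for $(p,q)$ near the diagonal of
$X\times X$, such that
\begin{equation}\label{eq:section}
\Phi_{\tau(p,q)}(p)=q,\qquad \tau(p,p)=0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Take a Heegaard splitting $E_{L_0}=U\cup(\Sigma\times[0,1])\cup C$, with $U$ a
handlebody and $C$ a compression body. If $L_0$ has $k$ components, then
$\pi_1C$ is the free product of $k$ copies of $\Z^2$ and a free group of some
rank~$r$. Stabilize so that $r\ge2$. Then $\Sigma$ has genus $k+r\ge3$.

Let $A\subset SU(N)^{k+r}$ be the set of irreducible representations
of~$\pi_1U$. Let $\mathbb T\subset SU(N)$ be the diagonal torus. Every
commuting pair in $SU(N)$ has the form $(vd_1v^{-1},vd_2v^{-1})$ with
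$v\in SU(N)$ and $d_1,d_2\in\mathbb T$. So the manifold
$(SU(N)\times\mathbb T\times\mathbb T)^k\times SU(N)^r$ maps analytically onto
$\Hom(\pi_1C,SU(N))$. Let $B$ be its open subset giving irreducible
representations. Reducible pairs have codimension at least two in $SU(N)^2$,
so $A$ and $B$ are connected. Since $\pi_1\Sigma$ surjects onto $\pi_1U$ and
$\pi_1C$, restriction gives analytic maps from $A$ and $B$ to~$\widetilde X$.

The semialgebraic set $Z_0=\{(a,b)\in A\times B\mid[a]=[b]\}$ has finitely many
path components. Every irreducible representation $\pi_{L_0}\to SU(N)$ comes
from a point of~$Z_0$.

Let $L$ be the union of $L_0$ with $M$ copies of $J$, stacked in
$\Sigma\times[0,1]$; the number $M$ is chosen below. Put
\[
Z=\big\{(a,\tau_1,\dots,\tau_M,b)\ \big|\
[\Phi_{\tau_M}\cdots\Phi_{\tau_1}(a)]=[b]\big\},
\]
where the parameters range over the open set on which the composition is
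defined. By Lemma~\ref{lem:block}(3), applied to $\tau_M$, this is a real
analytic manifold. It contains $Z_0$ as the locus where all $\tau_j$ vanish.

A point of $Z$ determines a representation of $\pi_L$. Take $a$ on $U$, the
representations of Lemma~\ref{lem:block} on the $M$ blocks, and on $C$ the
unique conjugate of $b$ which matches along $\Sigma\times1$. This depends
analytically on the point. On $Z_0$ it gives the irreducible representations
of~$\pi_{L_0}$. It remains to show that, for large $M$, the set $Z_0$ lies in
one component of~$Z$.

Let $(a_0,b_0),(a_1,b_1)\in Z_0$, and choose paths $a_s$ in $A$ and $b_s$ in
$B$ joining them. The paths $[a_s]$ and $[b_s]$ in $X$ have the same endpoints.
As $X$ is simply connected, there is a homotopy $p_{s,u}$ from
$p_{s,0}=[a_s]$ to $p_{s,1}=[b_s]$ which is constant in $u$ for $s=0,1$. For
all large $M$ the functions
\[
\tau_j(s)=\tau\big(p_{s,(j-1)/M},\,p_{s,j/M}\big),\qquad j=1,\dots,M,
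\]
are defined. By \eqref{eq:section}, $(a_s,\tau_1(s),\dots,\tau_M(s),b_s)$ is a
path in $Z$ joining the two given points of~$Z_0$. Since $Z_0$ has finitely
many path components, one value of $M$ serves to join them all.
\end{proof}

\subsection{Links which force ribbon behavior}

Every knot group has a finite index subgroup which embeds in a finitely
generated right-angled Artin group; see \cite{PW}, which completes work of
Agol, Liu and Wise. We need two known consequences.

\begin{lemma}\label{lem:special}
Let $\pi$ be a knot group.
\begin{enumerate}
\item $\pi$ has a faithful finite dimensional unitary representation.
\item Every unitary character of a finitely generated abelian subgroup of $\pi$
occurs in the restriction of a finite dimensional unitary representation
of~$\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is an observation of Agol; see \cite{Do}. A right-angled Artin group
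embeds in a right-angled Coxeter group. Consider the Tits representation of the
latter, with inner product $-s$ between the roots of noncommuting generators.
It is faithful for $s\ge1$, and hence for every transcendental~$s$. For small
$s$ the invariant form is positive definite. Now induce up to~$\pi$.

For (2), Minasyan \cite{Mi} shows that in a group which virtually embeds in a
right-angled Artin group, every finitely generated abelian subgroup is a
retract of a finite index subgroup. Extend the character over that subgroup and
induce.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
Increase $N$ so that $\pi_K$ embeds in~$U(N)$. Let $L_0$ be the split union of
$K$ and an unknot. For each $n$ with $2\le n\le N$, add to $L_0$ the components
provided by Theorem~\ref{thm:family} in dimension~$n$. After a small isotopy
they are all disjoint. Call the resulting link~$L_1$. Let $L=L_1\cup\alpha$,
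where $\alpha$ is provided by Theorem~\ref{thm:containment} for~$L_1$.

Given a concordance of $L$, let $V$ be the exterior of the annuli starting
at~$L_1$. Let $Q$ be the quotient of $G(V)$ by the normal closure of the
meridians of $L_1-K$. Killing these meridians in $\pi_1V$ gives $\pi_1W$, so
$Q$ is a quotient of~$\pi_1W$. Property (2) follows from
Theorem~\ref{thm:containment}.

The group $\pi_{L_0}=\pi_K*\Z$ surjects onto a free group of rank two. So it
has irreducible representations in $SU(n)$ arbitrarily close to the trivial
one. Thus the family of Theorem~\ref{thm:family}, viewed in $R_n(\pi_{L_1})$,
has the trivial representation in its closure. It also contains every
irreducible representation $\pi_K\to SU(n)$. By Theorem~\ref{thm:extension}
each of these extends to $G(V)$. The extension kills the meridians of $L_1-K$,
so it factors through~$Q$.

Characters of $\pi_K$ extend to $Q$, because $H_1(\pi_K)\cong H_1(Q)\cong\Z$.
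Every unitary representation of $\pi_K$ is a direct sum of irreducible special
unitary representations tensored with characters. This proves (3). Applying (3)
to a faithful representation gives~(1).
\end{proof}

\section{Replacement of components as a partial order}\label{sec:order}

Theorem~\ref{thm:ribbon} embeds $\pi_K$ in a quotient of $\pi_{K'}$. The
conjugating element need not come from $\pi_{K'}$, however, so the embedding is
only known to respect the peripheral structure at the level of characters. We
first show that characters suffice to recognize the peripheral subgroup when
the knot exterior contains an essential annulus.

\begin{proposition}\label{prop:peripheral}
Let $\pi$ be the group of a nontrivial torus knot, a cable knot, or a composite
knot, and let $T=\langle\mu,\lambda\rangle$ be its peripheral subgroup. There
is an integer $N$ with the following property. If $\iota\colon T\to\pi$ is an
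injective homomorphism such that
\begin{equation}\label{eq:trace}
\tr\rho(\iota(x))=\tr\rho(x)\qquad
\text{for all }x\in T\text{ and }\rho\in R_N(\pi),
\end{equation}
then $\iota(T)$ is conjugate into~$T$.
\end{proposition}

\begin{proof}
By adding trivial summands, \eqref{eq:trace} also holds in all dimensions less
than~$N$. The representations used below have dimensions depending only on
$\pi$, and we take $N$ larger than all of them. One dimensional representations
show that $\iota(x)$ is homologous to~$x$.

The piece of the JSJ decomposition which contains the boundary is Seifert
fibered. Let $S$ be its group and $h$ the class of a regular fiber. Cutting
along vertical annuli gives decompositions
\[
\pi=G_1*_{\langle h\rangle}\dots*_{\langle h\rangle}G_n,\qquad
S=T_1*_{\langle h\rangle}\dots*_{\langle h\rangle}T_n,\qquad n\ge2.
\]
Here $T_i\le G_i$ is abelian and $T_i/\langle h\rangle$ is a nontrivial cyclic
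group. For suitable elements $t_i\in T_i$ generating these cyclic groups we
have $T=\langle h,y\rangle$, where $y=t_1\cdots t_n$. Explicitly:
\begin{itemize}
\item For a composite knot, the $G_i$ are the groups of the prime summands, the
$T_i$ are their peripheral subgroups, and $h=\mu$.
\item For a cable knot, $n=2$, the group $G_1$ is that of the companion, $T_1$
is its peripheral subgroup, and $G_2=T_2\cong\Z$.
\item For a torus knot, $n=2$ and $G_i=T_i\cong\Z$.
\end{itemize}

A subgroup isomorphic to $\Z^2$ is conjugate into the group of a JSJ piece
\cite{Jo}. So $\iota(T)$ is conjugate into $S$ or into a nonabelian~$G_i$. We
rule out the second possibility. For a cable knot, $G_1$ does not surject onto
$H_1(\pi)$, whereas $\iota(\mu)$ generates it. For a composite knot, suppose
$\iota(T)\subset G_i$, and take $j\ne i$. The retraction $\pi\to G_j$ which
abelianizes the other factors kills $\iota(\lambda)$ but not~$\lambda$.
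Composing it with a faithful unitary representation of $G_j$
contradicts~\eqref{eq:trace}. So we may assume $\iota(T)\subset S$.

Choose faithful characters $\theta_i\colon T_i/\langle h\rangle\to U(1)$. By
Lemma~\ref{lem:special}(2) there is a unitary representation $\rho$ of $\pi$
whose restriction to each $T_i$ contains $1\oplus\theta_i\oplus\theta_i^2$. Let
$F$ be the fixed space of~$\rho(h)$. The group $S$ preserves $F$ and $F^\perp$,
and no element of $T_i-\langle h\rangle$ acts on $F$ as a scalar.

For $u_1,\dots,u_n\in U(F)$, extended by the identity on $F^\perp$, we get a
new unitary representation of $\pi$ by conjugating $\rho|_{G_i}$ by~$u_i$.
Equation \eqref{eq:trace} for $x=y$ is then a polynomial identity in the
$u_i^{\pm1}$. By Zariski density it holds for all $u_i\in GL(F)$. Take
\[
u_i=1+s_iE_i,\qquad E_i=e_i\otimes f_i,\qquad
e_i\in F,\quad f_i\in F^*,\quad f_i(e_i)=0.
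\]
For $t\in T_i$ acting on $F$ we have
\[
u_itu_i^{-1}=t+s_i[E_i,t]-s_i^2f_i(te_i)E_i .
\]
Consider a cyclically reduced word $x_1\cdots x_m$ with $m\ge2$ and
$x_j\in T_{i_j}-\langle h\rangle$. Its trace is a polynomial in the $s_i$ whose
term of top degree is
\begin{equation}\label{eq:top}
(-1)^m\prod_{j\in\Z/m}s_{i_j}^2\,f_{i_j}(x_je_{i_j})\,f_{i_j}(e_{i_{j+1}}).
\end{equation}
This is nonzero for generic $e_i$ and~$f_i$. On the other hand, an element
conjugate into some $T_i$ has constant trace.

It follows that $\iota(y)$ is conjugate in $S$ to a cyclically reduced word
with exactly one letter $t_i'$ from each~$T_i$. Let $i^+$ be the index which
follows $i$ in this word. Fix generic $e_1,\dots,e_n$, and regard
\eqref{eq:top} as a function of $f_i\in(F/\C e_i)^*$. It is a product of two
linear forms. Comparing $\iota(y)$ with $y$, the unordered pairs
$\{t_i'e_i,\,e_{i^+}\}$ and $\{t_ie_i,\,e_{i+1}\}$ span the same pair of lines
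in $F/\C e_i$. Since $\dim F\ge3$ and the $e_j$ are generic, we get $i^+=i+1$
modulo $n$, and $t_i'e_i\in\C e_i+\C\,t_ie_i$. Project this relation to the
summand $1\oplus\theta_i\oplus\theta_i^2$. It says that the Vandermonde
determinant of $1,\theta_i(t_i),\theta_i(t_i')$ vanishes. Hence
$t_i'\in t_i\langle h\rangle$.

So after conjugation in $S$ we have $\iota(y)\in y\langle h\rangle$. In the
free product $S/\langle h\rangle$ the element $y$ generates its own
centralizer. Therefore $\iota(T)\subset\langle h,y\rangle=T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\pi=\pi_K$ and $\pi'=\pi_{K'}$. Let $T=\langle\mu,\lambda\rangle$ and
$T'=\langle\mu',\lambda'\rangle$ be the peripheral subgroups, with their
oriented meridians and longitudes. If one knot is trivial then so is the other,
by Corollary~\ref{cor:unknot}. So assume both are nontrivial. Let $x\mapsto x'$
be the isomorphism $T\to T'$ taking $\mu,\lambda$ to $\mu',\lambda'$.

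Choose $N\ge2$ so large that:
\begin{itemize}
\item $\pi$ and $\pi'$ embed in $U(N)$;
\item some representation in $R_N(\pi')$ contains a faithful character $\theta$
of $T'$ in its restriction to~$T'$;
\item Proposition~\ref{prop:peripheral} holds for $\pi'$, if $K'$ is a torus,
cable or composite knot.
\end{itemize}

Apply $K\preceq K'$ to the link of Theorem~\ref{thm:ribbon}. Use a base path in
the boundary of the tubular neighborhood of the annulus, so that $x=x'$ in $Q$
for $x\in T$. Let $H\le Q$ be the image of~$\pi'$. There is $g\in Q$ such that
$\phi(x)=gxg^{-1}$ defines an injection $\phi\colon\pi\to H$. Let
$D\subset R_N(\pi')$ be the algebraic set of those $\rho$ which factor through
$H$ and satisfy
\begin{equation}\label{eq:match}
\tr\rho(\phi(x))=\tr\rho(x')\qquad\text{for all }x\in T.
\end{equation}
It contains the restriction of every representation of~$Q$. By
Theorem~\ref{thm:ribbon}(3), the polynomial map $\phi^*\colon D\to R_N(\pi)$ is
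surjective. In the same way, $K'\preceq K$ gives a quotient $H'$ of $\pi$, an
injection $\phi'\colon\pi'\to H'$, an algebraic set $D'\subset R_N(\pi)$, and a
surjection $\phi'^*\colon D'\to R_N(\pi')$.

Put $D_0=R_N(\pi')$ and $D_1=(\phi^*)^{-1}(D')\subset D$. Then
$f=\phi'^*\phi^*\colon D_1\to D_0$ is a surjective polynomial map. The sets
$D_{k+1}=f^{-1}(D_k)$ form a descending chain of real algebraic sets, so
$D_{k+1}=D_k$ for some~$k$. By surjectivity $f(D_{j+1})=D_j$ for all~$j$.
Applying $f$ repeatedly gives $D_1=D_0$. Thus $D=R_N(\pi')$. In particular a
faithful representation of $\pi'$ factors through $H$, so $H=\pi'$. By symmetry
$H'=\pi$. We now have injections $\phi\colon\pi\to\pi'$ and
$\phi'\colon\pi'\to\pi$, and \eqref{eq:match} holds for every
$\rho\in R_N(\pi')$.

We claim that, up to conjugation, $\phi$ is induced by a homeomorphism
$E_K\to E_{K'}$. Suppose first that $K'$ is not a torus, cable or composite
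knot. Then every injective endomorphism of $\pi'$ is surjective, by
Gonz\'alez-Acu\~na and Whitten \cite{GW}. Applying this to $\phi\phi'$ shows
that $\phi$ is an isomorphism. Moreover $E_{K'}$ contains no essential annulus,
so by Johannson's theorem \cite{Jo} the isomorphism is induced by a
homeomorphism.

In the remaining cases, Proposition~\ref{prop:peripheral} allows us to
conjugate $\phi$ so that $\phi(T)\subset T'$. Define $\iota\colon T'\to T'$ by
$\iota(x')=\phi(x)$. By \eqref{eq:match}, composition with $\iota$ permutes the
finitely many characters which occur in any given $\rho|_{T'}$. So
$\theta\circ\iota^k=\theta$ for some $k>0$, and $\iota^k$ is the identity.
Hence $\phi(T)=T'$. By Waldhausen's theorem \cite{Wa}, an injection of
nontrivial knot groups which respects the peripheral subgroups is induced by a
covering map of exteriors. This covering has one sheet on the boundary, so it
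is a homeomorphism. The claim follows.

By Gordon and Luecke \cite{GL}, a homeomorphism of nontrivial knot exteriors
preserves meridians. So after conjugation $\phi(\mu)=\mu'^{\pm1}$ and
$\phi(\lambda)=\lambda'^{\pm1}$. The first sign is positive, by
\eqref{eq:match} for one dimensional representations. By Kronheimer and Mrowka
\cite{KM}, there is a nonabelian representation $\rho\colon\pi'\to SU(2)$ with
$\rho(\mu'\lambda')=1$. If the second sign were negative, \eqref{eq:match}
would give $\rho(\mu'\lambda'^{-1})=1$. Then $\rho(\mu')=\pm1$ and $\rho$ would
be abelian. So both signs are positive. The homeomorphism therefore extends to
an orientation preserving homeomorphism of $S^3$ which takes $K$ to $K'$ as
oriented knots.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Let $K\cup J$ be a link. Since $\pi_{K'}\to\pi_1W$ is onto, each component of
$J$ is homotopic in $W$ to a curve in~$E_{K'}$. Represent these homotopies by
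generically immersed annuli \cite{FQ}. Remove each double point by a finger
move along an arc in one of the annuli which ends on~$E_{K'}$. This changes
only the curves at that end. The result is a concordance from $K\cup J$ to a
link with first component $K'$, so $K\preceq K'$. Since the knots are distinct,
Theorem~\ref{thm:main} gives $K'\not\preceq K$.
\end{proof}

\begin{remark}
For any knot $J_0$, and any nontrivial ribbon knot $R$ with Alexander
polynomial one, Corollary~\ref{cor:order} gives a link with first component
$J_0\#R$ which is not topologically concordant to any link with first
component~$J_0$. The two knots are smoothly concordant and have isomorphic
Alexander modules and Blanchfield forms. So the obstructions of \cite{CR},
which depend on the desired component only through its Alexander polynomial,
cannot detect this.
\end{remark}

Two questions remain. Our links have many components, and we do not know
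whether Theorem~\ref{thm:main} holds when only two-component links are used. We
also do not know whether $K\preceq K'$ implies that there is a homotopy ribbon
concordance from $K$ up to~$K'$. When $K$ is the unknot, $K\preceq K'$ holds
exactly when $K'$ is topologically slice, so this case is the topological
slice-ribbon problem.

\end{document}
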